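# Hamiltonian Simulation in Polylogarithmic Depth on Arbitrary Interaction Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quantum circuit that simulates any local Hamiltonian with $n$ qubits and $m$ terms, for time $t$ and to error $\varepsilon$, in depth $\tilde O(1+gt)$ with $\tilde O((n+m)(1+gt))$ gates. Here $g$ is the largest total interaction strength at one qubit, and $\tilde O$ hides factors polylogarithmic in all parameters, including $1/\varepsilon$. Nothing is assumed about the geometry or the degree of the interaction graph.

On every bounded-degree graph, expanders included, the gate count is $nt\cdot\mathrm{polylog}(nt/\varepsilon)$, which is optimal up to logarithmic factors. Such a bound was known for lattices of fixed dimension. We also obtain it for summable power-law interactions and for fermions. The algorithm adapts the method by which Liu and Yin parallelized classical single-site dynamics: perform all updates at once, then correct the errors in rounds, charging them to time-ordered chains of updates.

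## 1 Introduction

Simulating the evolution of a many-body system is the task for which quantum computers were first proposed [Fey82]. It is also a subroutine of many quantum algorithms for physics and chemistry.

Consider $n$ qubits, called *sites*. A *$k$-local Hamiltonian* is a sum
$$H=\sum_{j=1}^m h_jP_j,$$
where each $h_j$ is real and each $P_j$ is a Pauli string acting on between $1$ and $k$ sites. The goal is a circuit for $e^{-iHt}$. The basic method is the *product formula* [Llo96]:

- Cut time into steps of length $\delta$, and in each step apply the rotations $e^{-i\delta h_jP_j}$ one after another.

**Parallel Hamiltonian simulation.** In the physical system all terms act simultaneously. If every site feels a total interaction of strength $O(1)$, one may hope to simulate a unit of time with few layers of gates.

Haah, Hastings, Kothari and Low [HHKL18] achieved this on lattices of fixed dimension, with $nt\cdot\mathrm{polylog}(nt/\varepsilon)$ gates and depth $t\cdot\mathrm{polylog}(nt/\varepsilon)$. Their circuit cuts the system into blocks of logarithmic radius and needs these blocks to contain few qubits. On an expander, such a block contains polynomially many.

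For general interaction graphs, the bounds known to us lose more than a polylogarithmic factor.

- Taylor series and qubitization [BCC+15, LC19] have logarithmic dependence on $1/\varepsilon$. However, they use about $t\sum_j|h_j|$ sequential calls to the whole Hamiltonian, which means $\tilde O(n^2t)$ gates at bounded degree.
- Product formulas of order $p$ use $O_p(t(nt/\varepsilon)^{1/p})$ steps [CS19, CST+21]. The length of a step is exponential in $p$, so the best resulting overhead is subpolynomial but not polylogarithmic. At unbounded degree, the many non-commuting terms at each site must also be scheduled.
- Multi-product formulas [AAT24, Miz25] make the dependence on $1/\varepsilon$ polylogarithmic, but keep a small power of $n$.

This leaves the following question. *Can every local Hamiltonian of bounded strength be simulated with polylogarithmic depth and a near-linear number of gates per unit of time, whatever its interaction graph?*

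### 1.1 Our Results

We answer the question affirmatively.

**The strength criterion.** Our only assumption is the following.

**Condition 1.** Every site $v$ satisfies $\sum_{j:\,v\in\operatorname{supp}P_j}|h_j|\le g$.

Up to a factor $k$, this bounds the $\ell_\infty$ operator norm of the matrix $\rho(u,v)=\sum_{j:\,u,v\in\operatorname{supp}P_j}|h_j|$. It plays the role that a norm bound on Dobrushin's influence matrix plays in [LY21]. The value $g$ need not be small.

**Main theorems.**

**Theorem 1.1.** *Let $H$ be $k$-local and satisfy Condition 1. Let $t>0$, $\varepsilon\in(0,1/2)$ and $L_0=\log((n+m)(1+gt)/\varepsilon)$. Then $e^{-iHt}$ can be implemented to error $\varepsilon$ in diamond norm by a circuit with*
$$\text{depth }\ (1+gt)\cdot\mathrm{poly}(k,L_0)\qquad\text{and}\qquad\text{size }\ (n+m)(1+gt)\cdot\mathrm{poly}(k,L_0).$$

**Theorem 1.2 (informal).** *The same bounds hold for time-dependent Hamiltonians with efficiently computable coefficients. The total variation of the coefficients enters only inside the logarithm.*

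**Remark 1.3.** Our circuits use ancillas and two-qubit gates between arbitrary pairs of qubits, and all classical side computation is counted in the bounds. The polylogarithmic factors are large and have not been optimized. On lattices we do not improve on [HHKL18], whose gates are geometrically local.

**Consequences.** In the next two corollaries $t\ge1$.

**Corollary 1.4 (bounded degree).** *Suppose each term of $H$ is a Hermitian operator of norm at most $1$ on $O(1)$ sites, and each site lies in $O(1)$ terms. Then $nt\cdot\mathrm{polylog}(nt/\varepsilon)$ gates and depth $t\cdot\mathrm{polylog}(nt/\varepsilon)$ suffice.*

The corollary applies piece by piece to Hamiltonians that are constant on unit time intervals. For that class, [HHKL18] proves that $\tilde\Omega(nt)$ gates are necessary already on a line, even with ancillas and nonlocal gates.

**Corollary 1.5 (power laws).** *Let the sites form a box in $\mathbb Z^d$, with $d$ fixed. Suppose $H$ has one-site Pauli terms with coefficients at most $1$ in absolute value, and two-site Pauli terms with coefficients at most $\|u-v\|^{-\gamma}$ in absolute value, where $\gamma\ge d$. If the coefficients are computable in polylogarithmic time, the bounds of Corollary 1.4 hold, although $H$ may have $\Theta(n^2)$ terms.*

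Earlier algorithms for power laws [TGS+19, CST+21, LSTT23] reach at best $(nt)^{1+o(1)}\varepsilon^{-o(1)}$ gates.

**Corollary 1.6 (fermions).** *Theorem 1.1 also holds when each $P_j$ is a Hermitian product of an even number, at most $k$, of Majorana operators, and the sites in Condition 1 are the Majorana modes.*

### 1.2 Related Work and the Origin of the Method

Liu and Yin [LY21] simulate classical single-site dynamics in parallel, with a depth that depends on a norm of the influence matrix and not on the degree. They do not schedule conflicting updates. They perform all updates simultaneously and iterate. An error in iteration $\ell$ is charged to a time-ordered chain of $\ell$ updates, and the norm bound controls the total weight of these chains.

We follow this plan, but two of its steps have no quantum analogue. An update cannot be re-evaluated on a copy of an earlier state, which their correlated sampling requires. A wrong update also cannot be overwritten. We therefore perform the updates through a measurement that errs with probability proportional to the strength of the update and reports its errors. We then turn each chain into a new gate that cancels it.

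Several other ingredients come from earlier work.

- The measurement is a variant of the fractional-query gadget of Cleve, Gottesman, Mosca, Somma and Yonge-Mallo [CGM+09].
- Storing its control qubits in compressed form is an idea of Berry, Cleve and Gharibian [BCG14].
- That controlled Pauli operators can be applied in small depth goes back to Moore and Nilsson [MN01].
- Our repair gates form a random sample of terms, as in Campbell's qDRIFT [Cam19].
- Cancelling errors order by order is the principle of the Zassenhaus formula [Mag54] and of Trotter error compensation [ZSJZ25]. Estimating the error through a generator follows [CST+21].

The new point is that the errors of the measurement can be made both small and sparse. They can then be undone to first order, and the remainder can be handed to later rounds. This lets us run a Zassenhaus-type formula of logarithmic order, with superpolynomially many factors, in near-linear size.

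## 2 Preliminaries

**Pauli strings.** A *string* is $\pm$ a tensor product of the matrices $I,X,Y,Z$. Its *support* is the set of sites with a non-identity factor. Every string squares to $I$. Any two strings commute or anticommute, and they commute if their supports are disjoint.

If $P$ and $Q$ anticommute, then $-iPQ$ is a string with nonempty support contained in $\operatorname{supp}P\cup\operatorname{supp}Q$. In that case, for real $\vartheta$,
$$e^{-i\vartheta P}Qe^{i\vartheta P}=e^{-2i\vartheta P}Q=Q+2\vartheta(-iPQ)+E,\qquad \|E\|\le2\vartheta^2. \tag{1}$$
The *product* of a sequence $U_1,\dots,U_N$ is $U_N\cdots U_1$.

**Parameters.** Logarithms are to base $2$. We round $k$ up to a power of two. Let $L\ge512$ be a power of two with $k\le2^{L/4}$ and $n\le2^L$. We write $\mathrm{poly}$ for a polynomial in $k$ and $L$. For $1\le o\le L$ put
$$A=32kL^6,\qquad \theta_o=2^{-2L(2o-1)},\qquad \alpha_o=\frac{2^{-o}}{A},\qquad D_o=\frac{\alpha_o}{\theta_o}=2^{\ell_o}.$$
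Thus $\ell_o=2L(2o-1)-o-\log A$. Since $\log A\le L/2$, we have $\ell_o\ge L$.

**Computation models.** Circuits consist of one- and two-qubit gates. Ancillas start in $|0\rangle$ and are discarded at the end. Measurements, random bits and classical control are expressed in this model in the usual way.

A *word* has $\mathrm{poly}$ bits. A *local procedure* is a classical program that runs in $\mathrm{poly}$ time with read access to a shared table. We use two standard results.

**Fact 2.1** ([Bat68, Ben73]; see [BBG+13]). *A CRCW PRAM computation with $N$ processors, $M$ words of memory and $\mathrm{poly}$ steps, where $N,M\le2^{O(L)}$, can be evaluated and uncomputed on superposed inputs in depth $\mathrm{poly}$ and size $(N+M)\cdot\mathrm{poly}$.*

**Fact 2.2** ([LC19, GSLW19]). *Suppose a circuit of size $c$ has $K/\beta$ as its block on zero ancillas, where $K$ is Hermitian. Then $e^{-iKs}$ can be implemented to error $\eta$ in norm, with ancillas returned to zero, in size polynomial in $c$, $\beta|s|$ and $\log(1/\eta)$.*

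## 3 An Iterative Algorithm for Simulating a Slice

We first treat a short stretch of the evolution, written as a long sequence of tiny rotations.

**Definition 3.1 (slice).** A *slice* is a sequence of gates $e^{-i\theta_1P}$, each supported on between $1$ and $k$ sites. For every site $w$, the gates acting on $w$ are given distinct *ports* in $\{0,1\}^{\ell_1}$. We write $V$ both for the slice and for its product.

The slice has *memory $M$* if its gates have descriptions of length $\mathrm{poly}$ and local procedures with a table of $M\le 2^{O(L)}$ words can:

- find the string of a gate and its port at a given site;
- decide which of two gates comes first;
- find the gate with a given port at a given site, or report that there is none.

**Gates and chains.** The algorithm builds an ordered list of gates in $L$ rounds. A gate $a$ has a *level* $\operatorname{lv}(a)\in\{1,\dots,L\}$ and a string $P_a$. It stands for the rotation $e^{-i\theta_{\operatorname{lv}(a)}P_a}$. Round $o$ appends the gates of level $o$.

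The list begins with the *reference gates*. These are the gates of $V$ in reverse order with negated strings. They have level $1$, their product is $V^\dagger$, and they are never applied.

**Definition 3.2 (chain).** Let $c=(a_0,\dots,a_r)$, with $r\ge0$, be a strictly increasing sequence of gates in the list. Put $Q_0=P_{a_0}$ and $Q_i=-iP_{a_i}Q_{i-1}$. We call $c$ a *chain* if $P_{a_i}$ anticommutes with $Q_{i-1}$ for all $1\le i\le r$. Its string, order and weight are
$$Q(c)=Q_r,\qquad \operatorname{ord}(c)=\sum_{i=0}^r\operatorname{lv}(a_i),\qquad \operatorname{wt}(c)=2^r\prod_{i=0}^r\theta_{\operatorname{lv}(a_i)}.$$

For a chain of order $o\le L$, the choice of the angles gives
$$\operatorname{wt}(c)/\theta_o=2^{r(2L+1)}. \tag{2}$$
If $r\ge1$, all gates of the chain have level less than $o$, so the chain is determined before round $o$.

> **Algorithm 1.** For $o=1,\dots,L$:
>
> 1. **Plan.** If $o=1$, create one *planned gate* for each gate of $V$, with the same string. If $o\ge2$, then for each chain $c=(a_0,\dots,a_r)$ of order $o$ with $r\ge1$, create
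> $$N(c)=\left\lfloor \frac{\operatorname{lv}(a_0)}{o}\cdot\frac{\operatorname{wt}(c)}{\theta_o}\right\rfloor$$
> planned gates of level $o$ with string $-Q(c)$.
> 2. **Run.** Apply all planned gates of level $o$ in slot order, defined below. Each is *faulty* independently with a fixed probability $p_o\le2/D_o$. A faulty gate with string $P$ is followed by the unwanted rotation $e^{+i\alpha_oP}$. The set of faulty gates becomes known.
> 3. **Check.** Abort if some site lies in the support of more than $L$ faulty gates of this round.
> 4. **Repair.** Repeat the following step $4kL^3$ times. Select each unrepaired faulty gate independently with probability $1/(2kL^2)$. Each selected gate whose support meets no other selected gate is repaired by applying $e^{-i\alpha_oP}$, where $P$ is its string. After the last step, abort if a faulty gate remains unrepaired.

Lemma 3.4 gives every planned gate of level $o$ a port in $\{0,1\}^{\ell_o}$ at each site of its support. The *slot* of the gate is the pair $(v,x)$, where $v$ is the least site of its support and $x$ is its port at $v$. Slots are ordered lexicographically.

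Since $\alpha_o=D_o\theta_o$, we record an unwanted rotation in the list as $D_o$ *fault gates* with string $-P$, placed directly after the faulty gate. We record a repair as $D_o$ consecutive *repair gates* with string $P$. Repairs follow all planned and fault gates of their level, and are ordered by step and then by slot.

**Remark 3.3.** The planned gates are far too numerous to write down. Only the faulty ones are stored. The others are computed on demand from their slots.

The analysis rests on three lemmas and one theorem.

**Lemma 3.4 (few gates per site).** *Suppose rounds $1,\dots,o-1$ did not abort.*

1. *Every gate of level $o$ acts on between $1$ and $ko$ sites.*
2. *For each site $w$, the planned gates of level $o$ acting on $w$ have distinct ports in $\{0,1\}^{\ell_o}$.*
3. *If round $o$ does not abort, at most $4LD_o$ gates of level $o$ act on any site.*
4. *A local procedure with a table of $M+n\cdot\mathrm{poly}$ words finds the planned gate of level $o$ in a given slot and its string, or reports that the slot is empty.*

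**Lemma 3.5 (rare aborts).** *Each round aborts with probability $O(n2^{-L})$.*

**Lemma 3.6 (convergence).** *If no round aborts, the product of the applied gates is within $n2^{-L}$ of $V$ in operator norm.*

**Theorem 3.7 (running a round at once).** *For suitable $p_o\le2/D_o$, Step 2 can be implemented to error $O(n2^{-L})$ in diamond norm, in depth $\mathrm{poly}$ and size $(n+M)\cdot\mathrm{poly}$.*

We prove the lemmas in the rest of this section and the theorem in Section 4.

### 3.1 Counting and Locating the Gates

*Proof of Lemma 3.4.* We use induction on $o$. Part 1 holds because $\operatorname{supp}Q(c)$ is nonempty and lies in the union of the supports in $c$.

Write $\lambda=\log L$. Along with ports, we give *every* gate of level $o$ an *address* of $\ell_o+\lambda+2$ bits at each site $w$ of its support. Two bits give the type: reference, planned, fault or repair.

- For a reference or planned gate, the rest of the address is its port, padded with zeros.
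- For a fault or repair gate, it is the position of the corresponding faulty gate among those acting on $w$ ($\lambda$ bits, by Step 3), followed by the copy number ($\ell_o$ bits).

Addresses at $w$ within one level are distinct, so part 3 follows from part 2.

*Part 2.* At level $1$, planned and reference gates inherit their ports from the slice. Let $o\ge2$, and consider a planned gate that comes from a chain $c=(a_0,\dots,a_r)$, with $w\in\operatorname{supp}Q(c)$.

Each $P_{a_i}$ with $i\ge1$ anticommutes with $Q_{i-1}$, so its support meets that of an earlier gate of $c$. The supports in $c$ therefore form a connected family, and one of them contains $w$.

We list the gates of $c$ in a new order $b_0,\dots,b_r$. Let $w_0=w$, and let $b_0$ be the earliest gate of $c$ acting on $w$. For $i\ge1$, let $U_i$ be the union of the supports of $b_0,\dots,b_{i-1}$, so that $|U_i|\le kL$. Let $b_i$ be the earliest unlisted gate whose support meets $U_i$, and let $w_i$ be the least site of that intersection.

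The port consists of the following fields:

- the number $r$, in $\lambda$ bits;
- for each $i\ge0$, the level of $b_i$ and its address at $w_i$, in $\ell_{\operatorname{lv}(b_i)}+2\lambda+2$ bits;
- for each $i\ge1$, the rank of $w_i$ in $U_i$, in $\lambda+\log k$ bits;
- the copy number among the $N(c)$ gates, in $r(2L+1)$ bits, which suffices by (2).

From $w$ and these fields one recovers $b_0,b_1,\dots,b_r$ in turn, hence $c$, hence the planned gate. So the encoding is injective.

The levels sum to $o$, so $\sum_i\ell_{\operatorname{lv}(b_i)}=\ell_o-r(2L+\log A)$. Using $r\ge1$, the total length is
$$\ell_o-r\log A+\lambda+(r+1)(2\lambda+2)+r(\lambda+\log k)+r\ \le\ \ell_o-r(\log A-6\lambda-\log k-5)=\ell_o .$$
We pad with zeros to length $\ell_o$.

*Part 4.* Describe a gate by a tree.

- A reference gate, or a planned gate of level $1$, is a leaf naming a gate of $V$.
- A planned gate of higher level stores its copy number and has the gates of its chain as children.
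- A fault or repair gate stores its copy number and has the faulty planned gate as its only child.

A gate of level $o$ has at most $o$ leaves and $O(o)$ nodes, so its description has length $\mathrm{poly}$. The table consists of the table of the slice together with, for each finished round and each site, the descriptions and repair steps of the at most $L$ faulty gates acting there.

Given a tree, one pass from the leaves upward checks that it describes a gate. The same pass computes, for each node, its string, its addresses at all sites of its support, and the data that fix its position in the list. Each node takes $\mathrm{poly}$ time, given the results for its children.

To decode a slot $(v,x)$, parse $x$ recursively, starting from site $v$. Fault and repair addresses are resolved in the table. Reject if a field is invalid or if the levels at some node do not add up. There are $O(o)$ recursive calls. Finally, check that the resulting tree is a planned gate whose slot is $(v,x)$. The total time is $\mathrm{poly}$. ∎

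*Proof of Lemma 3.5.* At most $D_o$ planned gates of level $o$ act on a site, and each is faulty with probability at most $2/D_o$. So Step 3 aborts with probability at most $n2^L/L!$.

If it does not abort, there are at most $nL$ faulty gates, and each meets at most $d=kL^2$ others. In one step of the repair, an unrepaired gate is repaired with probability at least $\frac1{2d}(1-\frac d{2d})=\frac1{4d}$. After $4dL$ steps, some gate remains with probability at most $nLe^{-L}$. ∎

### 3.2 Convergence

*Proof of Lemma 3.6.* Fix the outcomes of all rounds. For $z\in[0,1]$ let
$$U_a(z)=\exp\!\big(-iz^{\operatorname{lv}(a)}\theta_{\operatorname{lv}(a)}P_a\big),$$
and let $W(z)$ be the product of the whole list, reference gates included. Then $W(0)=I$, and $W(1)$ is the product of the applied gates multiplied on the right by $V^\dagger$. It therefore suffices to show that $G(z)=iW'(z)W(z)^\dagger$ has norm at most $n2^{-L}$ for every $z\in[0,1]$.

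**Total weight of chains.** Call a chain *short* if its order is at most $L$. Call it *tracked* if it is short or is obtained by appending one gate to a short chain. By Lemma 3.4(3), every site $w$ satisfies
$$\sum_{a:\,w\in\operatorname{supp}P_a}2^{\operatorname{lv}(a)}\theta_{\operatorname{lv}(a)}\le\sum_{o=1}^L4L\,2^o\alpha_o=\frac{4L^2}{A}.$$
Hence the sum of $2^{\operatorname{ord}(c)}\operatorname{wt}(c)$ over one-gate chains is at most $4nL^2/A$.

If $c$ is short, then $Q(c)$ acts on at most $kL$ sites, and an appended gate must act on one of them. So the sum of $2^{\operatorname{ord}}\operatorname{wt}$ over the one-gate extensions of $c$ is at most
$$2\cdot kL\cdot\frac{4L^2}{A}\le\frac12$$
times its value on $c$. Summing over the lengths of chains gives
$$\sum_{c\text{ tracked}}2^{\operatorname{ord}(c)}\operatorname{wt}(c)\le\frac{8nL^2}{A}\le\frac nL. \tag{3}$$

**Expansion along chains.** Let $\Phi_a$ denote conjugation by the product of the $U_b(z)$ with $b$ after $a$. For a chain $c=(a_0,\dots,a_r)$ put
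$$\kappa(c)=\operatorname{lv}(a_0)\,z^{\operatorname{ord}(c)-1}\operatorname{wt}(c),\qquad T(c)=\kappa(c)\,\Phi_{a_r}(Q(c)).$$
By the product rule, $G(z)$ is the sum of $T(c)$ over the one-gate chains. Telescoping gives
$$\Phi_a(Q)=Q+\sum_{b>a}\Phi_b\big(U_bQU_b^\dagger-Q\big).$$
Only gates $b$ that anticommute with $Q$ contribute. Applying (1) to each of them,
$$T(c)=\kappa(c)Q(c)+\sum_{c'}\big(T(c')+E(c')\big),$$
where $c'=(c,b)$ ranges over the one-gate extensions of $c$, and
$$\|E(c')\|\le L\operatorname{wt}(c)\cdot2\theta_{\operatorname{lv}(b)}^2\le L\,2^{-2L}\operatorname{wt}(c').$$

We apply this identity to every short chain, starting with the one-gate chains. The result is
$$G(z)=\sum_{c\text{ short}}\kappa(c)Q(c)+\sum_{\substack{c\text{ tracked}\\ \operatorname{ord}(c)>L}}T(c)+\sum_{\substack{c\text{ tracked}\\ r\ge1}}E(c). \tag{4}$$
By (3), the second sum has norm at most $n2^{-L-1}$, and the third has norm at most $n2^{-2L}$.

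**Cancellation of short chains.** Consider the coefficient of $z^{o-1}$ in the first sum of (4). The one-gate chains contribute $o\theta_o\sum_{\operatorname{lv}(a)=o}P_a$, and in this sum the fault gates cancel the repair gates.

For $o=1$, the planned gates also cancel the reference gates, and there are no other chains of order $1$. So the coefficient is zero.

For $o\ge2$, the coefficient equals
$$\sum_{\operatorname{ord}(c)=o,\ r\ge1}\big(\operatorname{lv}(a_0)\operatorname{wt}(c)-o\,\theta_oN(c)\big)\,Q(c).$$
By the definition of $N(c)$, each bracket lies in $[0,o\theta_o)$. By (2), $o\theta_o\le L2^{-2L}\operatorname{wt}(c)$. So by (3), the first sum of (4) has norm at most $n2^{-2L}$.

Altogether, $\|G(z)\|\le n(2^{-L-1}+2\cdot2^{-2L})\le n2^{-L}$. ∎

## 4 Running a Round via Measurement

In this section we prove Theorem 3.7. Fix a round and write $\theta,\alpha,D$ for $\theta_o,\alpha_o,D_o$.

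The first lemma applies a product of strings at once, however their supports overlap.

**Lemma 4.1 (ordered products).** *Suppose quantum registers hold a list of $N\le2^{O(L)}$ strings, each on at most $kL$ sites and each multiplied by a power of $i$. The controlled operation that applies their product to the sites has depth $\mathrm{poly}$ and size $(n+N)\cdot\mathrm{poly}$.*

*Proof.* Split the strings into single-site factors, and sort these by site and then by position in the list. Multiply the factors at each site by a prefix computation, and add up all the phases. This expresses the product as $i^s\sigma_1\otimes\cdots\otimes\sigma_n$ with $\sigma_v\in\{I,X,Y,Z\}$.

By Fact 2.1 we can compute $(s,\sigma_1,\dots,\sigma_n)$ coherently. We then apply the phase $i^s$ and each $\sigma_v$ by controlled gates, and uncompute. ∎

The second lemma obtains a rotation from one controlled string. Let $R(\omega)=e^{\omega(|1\rangle\langle0|-|0\rangle\langle1|)}$, so that $R(\omega)|0\rangle=\cos\omega\,|0\rangle+\sin\omega\,|1\rangle$.

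**Lemma 4.2 (rotation with a reported fault).** *There are angles $0<\phi\le\psi\le\sqrt{2/D}$ and a number $p\le2/D$ such that the following holds for every string $P$. Prepare a qubit in the state $R(\phi)|0\rangle$, apply $-iP$ controlled on it, apply $R(-\psi)$ to it, and measure it. Then, independently of the input state and up to a phase:*

- *with probability $1-p$, the outcome is $0$ and $e^{-i\theta P}$ has been applied;*
- *with probability $p$, the outcome is $1$ and $e^{i\alpha P}e^{-i\theta P}$ has been applied.*

*Proof.* Let $\beta=\alpha-\theta=(D-1)\theta$, so that $\theta\le\beta\le1/2$. Define $\phi,\psi\in(0,\pi/2)$ by
$$\tan^2\phi=\tan\theta\tan\beta,\qquad \tan^2\psi=\tan\theta/\tan\beta.$$
The Kraus operators of the two outcomes are
$$K_0=\cos\psi\cos\phi\,(I-i\tan\theta\,P),\qquad K_1=-\sin\psi\cos\phi\,(I+i\tan\beta\,P).$$
They are scalar multiples of the unitaries $e^{-i\theta P}$ and $e^{i\beta P}$.

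Since $\tan x/x$ is increasing, $\tan^2\psi\le\theta/\beta=1/(D-1)$. Since $\tan\beta\le1$, we have $\phi\le\psi$. Finally,
$$p=\frac{\sin^2\psi\cos^2\phi}{\cos^2\beta}\le\frac{1}{(D-1)\cos^2\beta}\le\frac2D.\qquad∎$$

We will use one such control qubit for each slot, and hence $D$ of them for each site. Write a basis state of these $D$ qubits as $|T\rangle$, where $T$ is the set of qubits equal to $1$. Let
$$S|T\rangle=\sum_{x\notin T}|T\cup\{x\}\rangle,\qquad J=S-S^\dagger,$$
so that $R(\omega)^{\otimes D}=e^{\omega J}$.

Let $\Pi$ be the projection onto the sets of size at most $2L$, and let $J'=\Pi J\Pi$. Such sets can be stored as padded sorted lists in $\mathrm{poly}$ qubits.

**Lemma 4.3 (compressed control qubits).** *Let $|\omega|\le\sqrt{2/D}$.*

1. *On unit vectors supported on sets of size at most $L$, the operators $e^{\omega J}$ and $e^{\omega J'}$ differ by at most $2^{1-L}$.*
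2. *On sorted lists, $e^{\omega J'}$ can be implemented to error $2^{-L}$ with $\mathrm{poly}$ gates.*

*Proof.* A set of size $s$ has at most $D$ one-element extensions, and a set of size $s+1$ has $s+1$ subsets of size $s$. By Cauchy–Schwarz, $J$ and $J'$ therefore have norm at most $2\sqrt{(s+1)D}$ on vectors supported on sizes at most $s$.

On the vectors in part 1, the two Taylor series agree through order $L$. For $r>L\ge512$, the term of order $r$ in either series has norm at most
$$\frac{(2\sqrt2)^r(L+r)^{r/2}}{r!}\le\Big(\frac{4e}{\sqrt r}\Big)^r\le2^{-r}.$$
Summing over $r>L$ proves part 1.

For part 2, consider the following circuit.

1. Prepare a uniform superposition over $x\in\{0,1\}^{\ell_o}$.
2. Set a flag if $x\in T$, if $|T|=2L$, or if the list is malformed.
3. If the flag is not set, map $(T,x)$ to the pair consisting of $T\cup\{x\}$ and the rank of $x$ in that set. This map and its inverse are efficiently computable, so it can be done in place.
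4. Apply Hadamard gates to the $\log(2L)$ qubits that hold the rank.

The block of this circuit on zero ancillas is $\Pi S\Pi/\sqrt{2LD}$. A linear combination of the circuit and its inverse has the block $iJ'/(2\sqrt{2LD})$. Since $2\sqrt{2LD}\,|\omega|\le4\sqrt L$, Fact 2.2 applies to $e^{-i\omega(iJ')}=e^{\omega J'}$. ∎

*Proof of Theorem 3.7.* Assign the string $I$ to every empty slot. Applying Lemma 4.2 to all $nD$ slots in order performs Step 2 exactly, with $p_o=p$. The empty slots contribute only phases, and we ignore their outcomes.

Different slots use different control qubits, so this procedure can be rearranged into four stages:

- (a) Apply $e^{\phi J}$ to the $D$ control qubits of each site.
- (b) Apply, in slot order, $-iP$ for every slot whose control qubit is $1$, where $P$ is the string of the slot.
- (c) Apply $e^{-\psi J}$ to the control qubits of each site.
- (d) Measure all control qubits.

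Replace $J$ by $J'$ in the $2n$ operators of stages (a) and (c), from the last to the first, so that each replacement acts on a state of the unmodified procedure.

In stage (a), the register holds the empty set. In stage (c), the size of its set is binomially distributed with mean $D\sin^2\phi\le2$, because stage (b) does not change the sets. The component with size above $L$ then has squared norm at most $2^L/L!\le4^{-L}$.

By Lemma 4.3(1), each replacement changes the state by $O(2^{-L})$. This holds for every input, including one entangled with a reference system.

The modified procedure only involves sets of size at most $2L$, so it can be run on sorted lists. Stages (a) and (c) are implemented by Lemma 4.3(2), for all sites in parallel.

For stage (b), we compute the strings of the at most $2Ln$ listed slots by Lemma 3.4(4) and Fact 2.1. We apply their product by Lemma 4.1 and uncompute the strings. After stage (d), the faulty gates are found from their slots in the same way. The total error is $O(n2^{-L})$. ∎

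## 5 Parallel Implementation

### 5.1 One Slice

**Proposition 5.1.** *A slice with memory $M$ can be implemented to error $O(nL2^{-L})$ in diamond norm, in depth $\mathrm{poly}$ and size $(n+M)\cdot\mathrm{poly}$.*

*Proof.* We implement Algorithm 1. Step 1 requires no work, and Step 2 is Theorem 3.7. Step 3, the selections in Step 4 and the update of the table are PRAM computations with $n\cdot\mathrm{poly}$ processors. They are covered by Fact 2.1.

It remains to apply the repairs of one step. Let $C$ be the string $P$ controlled on an ancilla. Then
$$C\,(e^{-i\alpha X}\otimes I)\,C=e^{-i\alpha X\otimes P},$$
which applies $e^{-i\alpha P}$ when the ancilla is $|+\rangle$. The repairs of one step have disjoint supports, so all of them can be done with two calls to Lemma 4.1 and one layer of rotations on $nL$ ancillas. Unused ancillas are given the string $I$. There are $L$ rounds, so the depth and size are as claimed.

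With exact Steps 2, Algorithm 1 applies a random unitary whose distribution does not depend on the input state. By Lemmas 3.5 and 3.6, this unitary is within $n2^{-L}$ of $V$ up to a phase, except with probability $O(nL2^{-L})$. The $L$ uses of Theorem 3.7 add an error of $O(nL2^{-L})$. ∎

### 5.2 The Whole Evolution

**Theorem 5.2 (Theorems 1.1 and 1.2, formally stated).** *Let $H(s)=\sum_{j=1}^mh_j(s)P_j$, for $s\in[0,t]$, be $k$-local. Suppose $|h_j(s)|\le\bar h_j$, where the numbers $\bar h_j$ satisfy Condition 1. Let $\Lambda$ be the sum of the total variations of the functions $h_j/g$, and let*
$$L_0=\log\big((n+m)(1+gt)(1+\Lambda)/\varepsilon\big).$$
*Suppose each $h_j/g$ can be evaluated to $O(L_0)$ bits by a program whose length and running time are polynomial in $L_0$. Then the time-ordered evolution under $H(s)$ can be implemented to error $\varepsilon$ in depth $(1+gt)\cdot\mathrm{poly}(k,L_0)$ and size $(n+m)(1+gt)\cdot\mathrm{poly}(k,L_0)$.*

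For a constant Hamiltonian, $\Lambda=0$ and the programs simply store the coefficients. This gives Theorem 1.1.

*Proof.* Rescale time so that $g=1$. Then $\sum_j\bar h_j\le n$. We may assume $t\ge\varepsilon/(2n)$, since otherwise the empty circuit works. Let $L$ be the least power of two above $cL_0$, for a sufficiently large constant $c$.

Divide $[0,t]$ into $\lceil t/\alpha_1\rceil=\lceil64kL^6t\rceil$ intervals of equal length $\delta\le\alpha_1$. We approximate the evolution over each interval by a slice.

*The slice.* Divide the interval into $2^L$ equal steps, and fix a time $s_i$ in step $i$. Put $q=2^L\theta_1/\delta$. Evaluate $h_j(s_i)$ to within $2^{-L}$, clip it to $[-\bar h_j,\bar h_j]$, and round it toward zero to an integer multiple $n_{ij}q$ of $q$.

The slice consists, for $i=1,\dots,2^L$ and within each $i$ for $j=1,\dots,m$, of $|n_{ij}|$ gates with string $\operatorname{sign}(n_{ij})P_j$. For each $i$ and $j$, these gates multiply to $\exp(-i\,\delta2^{-L}n_{ij}q\,P_j)$.

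*Its error.* Freezing $H(s)$ on each step costs at most $\Lambda2^{-L}$. Rounding the coefficients costs at most $\delta m(q+2^{-L})\le2m2^{-L}$. Splitting each step into its terms costs at most $2^L(n\delta2^{-L})^2\le n^22^{-L}$, by the first-order product formula bound.

*Its ports.* At each site $w$, reserve a block of $\lfloor\bar h_j/q\rfloor$ consecutive integers for every term $j$ acting on $w$. The blocks have total length at most $1/q\le D_1/2^L$. The port of a gate at $w$ is the pair consisting of its step $i$ and the position of its copy number within the block of its term. This fits in $\ell_1$ bits.

The table stores the terms, their programs and the block boundaries. The procedures required by Definition 3.1 are then binary searches and evaluations of coefficients. So the slice has memory $(n+m)\cdot\mathrm{poly}$.

Apply Proposition 5.1 to the slices in turn. The total error is
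$$\lceil64kL^6t\rceil\cdot O\big((nL+n^2+m+\Lambda)2^{-L}\big),$$
which is at most $\varepsilon$ when $c$ is large enough. The depth and size are as stated. ∎

**Remark 5.3 (bounded precision).** Approximating every gate from a fixed finite universal set, by the Solovay–Kitaev theorem, changes the bounds only by a polylogarithmic factor.

## 6 Applications

### 6.1 Bounded-Degree and Power-Law Interactions

*Proof of Corollary 1.4.* Expand each term in the Pauli basis and drop multiples of the identity. This gives $k=O(1)$, $m=O(n)$ and $g=O(1)$. Apply Theorem 1.1. ∎

*Proof of Corollary 1.5.* There are $O(n)$ possible displacements $u-v$ in the box. The sum of $\|u-v\|^{-\gamma}$ over all nonzero displacements is $O(\log n)$, so we may take $g=O(\log n)$.

In the proof of Theorem 5.2, reserve one block for each displacement and each ordered pair of Pauli letters, and one block for each one-site letter. A block whose second site falls outside the box stays empty. The block boundaries are now the same at every site, and the coefficients are computed rather than stored.

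The slices therefore have memory $n\cdot\mathrm{poly}$, and Proposition 5.1 gives size $n\cdot\mathrm{poly}$ per slice. The number of terms enters only through $L$. ∎

### 6.2 Fermions

*Proof of Corollary 1.6.* Represent the Majorana operators on qubits by
$$\gamma_{2v-1}=Z_1\cdots Z_{v-1}X_v,\qquad \gamma_{2v}=Z_1\cdots Z_{v-1}Y_v.$$
Take the modes as sites and the Hermitian even monomials as strings. All properties of strings listed in Section 2 continue to hold. The only other use of the Pauli structure is in Lemma 4.1, which we now reprove for monomials.

Concatenate the given monomials and sort their factors stably by index, using a sorting network. Distinct Majorana operators anticommute, and a stable sort preserves the order of equal ones. So the sort multiplies the product by the sign of the permutation, which is determined by the parity of the number of swaps.

Cancel equal factors in pairs. The remaining monomial acts on qubit $v$ as $X^aY^bZ^c$, where $a$ and $b$ indicate whether $\gamma_{2v-1}$ and $\gamma_{2v}$ occur, and $c$ is the parity of the number of factors with index above $2v$. A prefix computation finds these data for all $v$. The rest of the proof of Lemma 4.1 is unchanged. ∎

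## 7 Conclusion and Open Problems

We have shown that a bound on the interaction strength at each qubit is enough to simulate a local Hamiltonian with polylogarithmic depth and near-linear size per unit of time. As with classical single-site dynamics, the cost is governed by the total weight of time-ordered chains of updates, and the degree and geometry of the graph do not enter.

**Open problems.**

- Does the same bound hold for local Lindbladians, and in particular for quantum Gibbs samplers? The usual dilation has unbounded strength, so Theorem 5.2 does not apply to it.
- What is the least possible power of the logarithm, and how few ancillas suffice?
- On a bounded-degree graph, can the same bounds be achieved using only gates along the edges of that graph?
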